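\documentclass[oneside]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}{Corollary}
\renewcommand{\themaincor}{\Alph{maincor}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\W}{\mathcal W}
\newcommand{\trees}{\mathcal Trees}
\newcommand{\Diff}{\operatorname{Diff}^{\infty}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\In}{\Pi^{\mathrm{in}}}
\newcommand{\Mid}{\Pi^{\mathrm{mid}}}
\newcommand{\Out}{\Pi^{\mathrm{out}}}

\begin{document}

\title{Non-Classifiability of Kolmogorov Diffeomorphisms in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gerber and Kunde proved that isomorphism and Kakutani equivalence of smooth Kolmogorov diffeomorphisms of the five-dimensional torus are complete analytic sets, and hence not Borel. We prove this on $\T^d$ for every $d\ge3$. The range is optimal, because in dimension two these diffeomorphisms are classified by entropy. In particular, there is a volume-preserving $C^\infty$ diffeomorphism of $\T^3$ that is Kolmogorov but not Bernoulli. In fact there are uncountably many, all of the same entropy and no two Kakutani equivalent.
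\end{abstract}

\maketitle

\section{Introduction}

The isomorphism problem, which goes back to von Neumann, asks for a classification of measure-preserving transformations up to measurable conjugacy. Ornstein solved it for Bernoulli shifts, where entropy is a complete invariant \cite{Or70}. For wider classes the answer is negative in a strong sense. Foreman, Rudolph, and Weiss \cite{FRW} showed that the isomorphic pairs of ergodic transformations form a complete analytic set. Such a set is not Borel, so there are no Borel complete invariants whose comparison is Borel. Foreman and Weiss \cite{FW} reached the same conclusion for smooth diffeomorphisms of $\T^2$. Gerber and Kunde \cite{GK1} extended both results to Kakutani equivalence, under which two ergodic transformations are identified if they have isomorphic first return maps.

The Kolmogorov automorphisms, or $K$-automorphisms, are those whose non-trivial factors all have positive entropy. They include the Bernoulli shifts, and Ornstein showed that the inclusion is strict \cite{Or73}. In the work closest to ours, Gerber and Kunde \cite{GK2} proved that isomorphism and Kakutani equivalence are complete analytic for $C^\infty$ volume-preserving $K$-diffeomorphisms of $\T^5$. They later treated zero-entropy mixing diffeomorphisms, again on $\T^5$ \cite{GK3}.

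How far the dimension can be lowered depends on an older question. By Pesin's theory \cite{Pe}, a smooth area-preserving $K$-diffeomorphism of a surface is Bernoulli. Katok's method \cite{Ka80} gives non-Bernoulli $K$-diffeomorphisms in dimension five, and Kanigowski, Rodriguez Hertz, and Vinhage \cite{KRV} found some in dimension four. These examples are skew products over Anosov maps. In dimension three such a skew product is an isometric extension, and it is Bernoulli as soon as it is weakly mixing \cite{Ru}. The two properties also coincide for a class of partially hyperbolic diffeomorphisms of $\T^3$ \cite{PTV}. Whether they coincide for all diffeomorphisms in dimension three is recorded as an open problem in \cite{KRV,PTV,GK2}. It is also asked in \cite{GK2} whether dimension four admits uncountably many non-isomorphic $K$-diffeomorphisms of one entropy.

We prove the anti-classification theorem of \cite{GK2} on $\T^d$ for all $d\ge3$, which answers both questions. We do not treat manifolds such as $S^3$. The real-analytic case is also left open, since our maps are infinitely tangent to the identity along a set of fixed points.

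Several ingredients come from earlier work. Coding a tree by groups of involutions acting on random words is the method of \cite{FRW}. Separating words in a way that survives Kakutani equivalence follows \cite{Fe,ORW,GK1}, and the use of the product with a Bernoulli shift follows \cite{ORW,GK2}. Obtaining the $K$-property from a random time change is due to Meilijson \cite{Me} and Katok \cite{Ka80}. We use Katok's Bernoulli map \cite{Ka79} and conjugations in the style of Anosov and Katok \cite{AK}. The realization of a prescribed map along a slow passage is in the spirit of \cite{BGH}, and cancelling hyperbolicity by exchanging stable and unstable directions recalls the argument of Ma\~n\'e and Bochi \cite{Bo}. The main new step is the exact cancellation scheme of Section~\ref{sec:C}.

\section{Statement of Results and Outline of Proofs}

\subsection{Results for smooth $K$-diffeomorphisms}
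Let $\lambda$ be Lebesgue measure. Let $\mathcal K^d$ be the set of $K$-automorphisms in $\Diff(\T^d,\lambda)$, with the $C^\infty$ topology. The space $\trees$ is recalled in Section~\ref{sub:trees}.

\begin{maintheorem}\label{A}
For every $d\ge3$ there are continuous maps $\Phi_0,\Phi_1:\trees\to\mathcal K^d$ such that:
\begin{enumerate}[label=(\alph*)]
\item if $\mathcal T$ has an infinite branch, then $\Phi_0(\mathcal T)$ and $\Phi_1(\mathcal T)$ are isomorphic;
\item otherwise they are not Kakutani equivalent.
\end{enumerate}
All the diffeomorphisms $\Phi_\iota(\mathcal T)$ have the same entropy.
\end{maintheorem}

\begin{maincor}
Isomorphism and Kakutani equivalence on $\mathcal K^d$ are complete analytic subsets of $\Diff(\T^d,\lambda)^2$ if $d\ge3$. They are Borel if $d\le2$.
\end{maincor}

\begin{proof}
The set $\mathcal K^d$ is Borel and both relations are analytic \cite[Sections~1--3]{GK2}. For $d\ge3$, Theorem~\ref{A} reduces a complete analytic set to each of them. For $d\le2$ every element of $\mathcal K^d$ is Bernoulli \cite{Pe}. Isomorphism is then equality of entropy, and there is at most one Kakutani class \cite{ORW}.
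\end{proof}

\begin{maincor}
For every $d\ge3$ there are uncountably many pairwise non-Kakutani equivalent elements of $\mathcal K^d$ with the same entropy. All but at most one of them are not loosely Bernoulli, and so not Bernoulli.
\end{maincor}

\begin{proof}
Kakutani classes are analytic. If $\Phi_0$ and $\Phi_1$ met only countably many of them, the trees without an infinite branch would form an analytic set, which is false. Loosely Bernoulli maps of finite positive entropy form a single class \cite{ORW}.
\end{proof}

\subsection{Outline of the proof}
In Section~\ref{sec:words} we attach to each tree, and each sequence of positive integers $L_j\to\infty$, two ergodic zero-entropy automorphisms $T^0$ and $T^1$. Both are extensions of an odometer that does not depend on the tree.

\begin{maintheorem}\label{B}
\begin{enumerate}[label=(\alph*)]
\item If $\mathcal T$ has an infinite branch, there is an isomorphism from $T^0$ to $T^1$ that induces the identity on the odometer.
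\item If $B\times T^0$ and $B\times T^1$ are Kakutani equivalent for some finite-entropy Bernoulli shift $B$, then $\mathcal T$ has an infinite branch.
\end{enumerate}
\end{maintheorem}

In Section~\ref{sub:katok} we fix a Bernoulli diffeomorphism $B$ of an annulus and a bounded integer-valued function $\varphi$ that measures its winding.

\begin{maintheorem}\label{C}
Let $d\ge3$. There are a sequence $L_j\to\infty$, an integrable integer-valued function $r>\max\varphi$ on the odometer, and continuous maps $\Phi_0,\Phi_1:\trees\to\Diff(\T^d,\lambda)$ such that $\Phi_\iota(\mathcal T)$ is isomorphic to the tower over $B\times T^\iota$ with height function $r-\varphi$.
\end{maintheorem}

\begin{proof}[Proof of Theorem \ref{A}]
The towers are $K$-automorphisms by Proposition~\ref{prop:K} below. Their entropy is $h(B)/\int(r-\varphi)$ by Abramov's formula. The isomorphism in Theorem~\ref{B}(a) preserves $r$, so it lifts to the towers. Since a tower is Kakutani equivalent to its base, Theorem~\ref{B}(b) gives (b).
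\end{proof}

For $d=3$, the diffeomorphisms of Theorem~\ref{C} are time-one maps of flows, altered in one flow box. The flows have a section with coordinates $(u,\theta)$ and are very slow near $\theta=0$. There a small perturbation can delay orbits and permute rectangles of the section, which is enough to build $T^\iota$. In the flow box we apply a Bernoulli map $g$ to the coordinate $u$ and the time modulo one.

Smoothness forces transition regions, in which $g$ is composed with arbitrary delays. We never analyse the dynamics there. Instead we choose $g$ so that a delay of $1/2$ reverses it, and we arrange that every passage through a transition region is later undone by its exact inverse.

\section{Preliminary material}

\subsection{The space of trees}\label{sub:trees}
A tree is a non-empty subset of $\mathbb N^{<\mathbb N}$ that is closed under initial segments. We give the set $\trees$ of all trees the product topology. The trees with an infinite branch form a complete analytic set \cite[Section~27]{Ke}. Fix an enumeration $\nu_0=\emptyset,\nu_1,\dots$ of $\mathbb N^{<\mathbb N}$ in which each sequence comes after its proper initial segments.

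\subsection{Towers as quotients}
Let $Q$ be a finite measure space. For a function $t$ on $Q$, the \emph{twist} $\sigma^t$ of $\R\times Q$ is $(s,q)\mapsto(s+t(q),q)$. We put $\sigma=\sigma^1$.

Let $D$ be an automorphism of $\R\times Q$ that commutes with $\sigma$. Suppose it sends each $x\in[0,1)\times Q$ into $[-n(x),1-n(x))\times Q$, where $n\ge1$ is an integrable integer-valued function. We write $\sigma_D$ for the map induced by $\sigma$ on the space of $D$-orbits. It is the tower of height $n$ over the map induced by $D$ on $\T\times Q$. Two operations leave $\sigma_D$ unchanged:
\begin{itemize}
\item conjugating $D$ by an automorphism that commutes with $\sigma$;
\item replacing $D$ by its first return map to a $\sigma$-invariant set that meets almost every orbit.
\end{itemize}

\subsection{A reversible Katok map}\label{sub:katok}

\begin{lem}\label{lem:g}
There is an area-preserving $C^\infty$ diffeomorphism $g$ of the strip $\mathbb S=\R\times[0,1]$ with the following properties.
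\begin{enumerate}[label=(\alph*)]
\item It is infinitely tangent to the identity along $\partial\mathbb S$, and $\sigma^{1/2}g\sigma^{-1/2}=g^{-1}$. In particular $g$ commutes with $\sigma$.
\item The map $B$ induced by $g^2$ on the annulus $\mathbb S/\sigma$ is Bernoulli.
\item Divide $\mathbb S$ into dyadic squares of one size, and let $\xi$ be a measurable function. Suppose that, for $z,z'$ in a set of full measure, $\xi(z)=\xi(z')$ whenever $g^{2m}z$ and $g^{2m}z'$ share a square for all large $m$, and also whenever they do so for all large $-m$. Then $\xi$ is almost everywhere constant.
\end{enumerate}
\end{lem}

\begin{proof}
We recall Katok's construction \cite{Ka79}; see also \cite{BP} and the summary in \cite[Section~4]{PSS}. The automorphism $A=\left(\begin{smallmatrix}5&8\\8&13\end{smallmatrix}\right)$ of $\T^2$ fixes the four points of order at most two. Near each of them, in orthonormal eigencoordinates, it is the time-one map of a multiple of the vector field $(s_1,-s_2)$. One slows down all four fields by the same function of $s_1^2+s_2^2$. For a suitable function, and after a radial change of chart at the four points, the resulting map $g_0$ has these properties:
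\begin{itemize}
\item It is a $C^\infty$ diffeomorphism, infinitely tangent to the identity at the four points. It preserves a smooth area form, which is standard in the new charts.
\item It is Bernoulli and has non-zero Lyapunov exponents.
\item Off the four points it has two continuous transverse invariant foliations with smooth leaves. Almost every leaf is a global Pesin manifold, and the holonomies are absolutely continuous.
\end{itemize}

Since $A$ is symmetric, the rotation $J$ by $\pi/2$ conjugates $A$ to $A^{-1}$. It also reverses the slowed fields and commutes with the radial changes of chart. Hence $Jg_0J^{-1}=g_0^{-1}$, and $J$ preserves the area form.

Pass to the sphere $\T^2/\pm\Id$. There $J$ is an involution whose only fixed points are the images of $(0,0)$ and $(\frac12,\frac12)$. Blow these two points up to circles, using the angle and the squared radius as coordinates. Smooth the other two cone points by doubling the angle. By the infinite tangency, $g_0$ induces a smooth area-preserving map of the resulting annulus, infinitely tangent to the identity along the boundary. The involution $J$ acts freely on this annulus. Moser's theorem \cite{Mo}, applied to the quotient by $J$, gives coordinates in which the area is standard and $J=\sigma^{1/2}$.

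Let $g$ be the lift to $\mathbb S$ that fixes $\R\times\{0\}$ pointwise. Then $\sigma^{1/2}g\sigma^{-1/2}=g^{-1}$, since both sides are lifts of one map and agree on that line. On $\R\times\{1\}$ the map $g$ is a translation equal to its own inverse, so it is the identity. This proves (a). Part (b) holds because $B$ is a factor of $g_0^2$.

The foliations lift to the interior of $\mathbb S$ minus a discrete set. By the Borel--Cantelli lemma, a typical orbit approaches this set and the edges of the squares only subexponentially. Arcs of its stable leaf shrink exponentially. This remains so in $\mathbb S$, since our changes of coordinates distort lengths by at most a power of the distance to the four points. Thus, on a set of full measure, $\xi$ is constant along stable leaves, and likewise along unstable leaves. By Hopf's argument $\xi$ is almost everywhere constant on each product neighbourhood of the foliations. Their domain is connected, so (c) follows.
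\end{proof}

For $z\in[0,1)\times[0,1]$, let $\varphi(z)$ be the integer part of the first coordinate of $g^2z$. Let $T$ be an automorphism of a probability space $Y$, and let $r>\max\varphi$ be an integrable integer-valued function on $Y$. The tower over $B\times T$ with height $r-\varphi$ is $\sigma_D$ for
\begin{equation}\label{eq:model}
D(z,y)=(\sigma^{-r(y)}g^2z,\,Ty),\qquad (z,y)\in\mathbb S\times Y.
\end{equation}

\begin{prop}\label{prop:K}
If $T$ is ergodic, this tower is a $K$-automorphism.
\end{prop}

\begin{proof}
Call the tower $f$, and write its points as $(z,y,i)$ with $0\le i<r(y)-\varphi(z)$. Take a dyadic grid so fine that $\varphi(z)$ is determined by the squares containing $z$ and $Bz$. Then $y$, $i$ and the $B$-name of $z$ generate a factor. These factors increase to the whole system, so it is enough to show that each is $K$.

Let $\mathcal A$ be generated by $y$, $i$ and the entries of the name with index $m\ge0$. Then $f^{-1}\mathcal A\subset\mathcal A$, and $\bigvee_n f^n\mathcal A$ is the factor. By the Rokhlin--Sinai theorem \cite{RS}, any function $\xi$ measurable for the Pinsker algebra of the factor is $f^{-n}\mathcal A$-measurable for all $n$.

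Regard $\xi$ as a $D$-invariant function on $\mathbb S\times Y$. Suppose $g^{2m}z$ and $g^{2m}z'$ share a square for all $m\ge m'$. Applying $D^{m'}$, we see that the $f^n$-images of the classes of $(z,y)$ and $(z',y)$ lie in one atom of $\mathcal A$ for large $n$. So $\xi(z,y)=\xi(z',y)$ off a null set. The same argument works for negative times, using the entries $m\le0$. By Lemma~\ref{lem:g}(c), $\xi$ depends only on $y$. It is then $T$-invariant, and hence constant.
\end{proof}

\section{Construction of the zero-entropy systems}\label{sec:words}

Let $E_j=\mathbb F_2^{4j+8}$, with the standard inclusions $E_j\subset E_{j+1}$. Write $e_{\nu_m}$ for the $m$-th basis vector. Put
\[
V_j^\ell=\mathbb F_2\times (E_j)^\ell,\qquad \W_j=V_j^j\qquad(j,\ell\ge0).
\]
Coordinates are numbered from $0$, and $[w]_\ell$ is the truncation of $w$ after coordinate $\ell$. Let $\W_j^\iota$ be the set of $w\in\W_j$ whose zeroth coordinate is $\iota$.

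For a sequence $\nu$ of length $\ell$, put $\gamma_\nu=(1,e_{\nu|1},\dots,e_{\nu|\ell})$. Let $G_j^\ell\subset V_j^\ell$ be the span of the $\gamma_\nu$ with $\nu\in\mathcal T\cap\{\nu_0,\dots,\nu_j\}$ of length $\ell$. These groups increase with $j$, and truncation maps $G_j^{\ell+1}$ into $G_j^\ell$.

Fix $j$ and $\ell\le j$, and let $w,w'\in\W_{j+1}$. We call a pair of indices $(i,i')$ \emph{diagonal} if $i=i'$ and $[w']_\ell-[w]_\ell\in G_j^\ell$. A \emph{match} is a family of pairs that is strictly increasing in both entries.

\begin{lem}\label{lem:words}
Let $k_j$ be a sufficiently large multiple of $2^j|\W_j|$, the bound depending only on $j$. There are maps $\Lambda_{j,i}:\W_{j+1}\to\W_j$, $1\le i\le k_j$, which depend only on $\mathcal T\cap\{\nu_0,\dots,\nu_j\}$ and satisfy the following for $1\le\ell\le j$.
\begin{enumerate}[label=\rm(P\arabic*)]
\item For $w\in\W_{j+1}^\iota$, the sequence $(\Lambda_{j,i}w)_i$ lies in $\W^\iota_j$ and contains each element of $\W_j^\iota$ equally often.
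\item If $[w']_\ell-[w]_\ell=\gamma\in G_j^\ell$, then $[\Lambda_{j,i}w']_\ell-[\Lambda_{j,i}w]_\ell=\gamma$ for all $i$.
\item Let $\pi:\W_j\to V_j^\ell$ and $w,w'\in\W_{j+1}$. Any match of non-diagonal pairs $(i,i')$ with $\pi(\Lambda_{j,i}w)=[\Lambda_{j,i'}w']_\ell$ has fewer than $2^{-j}k_j$ members.
\end{enumerate}
\end{lem}

\begin{proof}
Write $k=k_j$. Let $\Lambda_{j,i}$ preserve the zeroth coordinate, and let the $\ell$-th coordinate of $\Lambda_{j,i}w$ be $F_i^\ell([w]_\ell)$. Here $F_i^\ell:V_{j+1}^\ell\to E_j$ is required to satisfy $F_i^\ell(x+\gamma)=F_i^\ell(x)+\gamma^{(\ell)}$ for $\gamma\in G_j^\ell$, where $\gamma^{(\ell)}$ is the last coordinate of $\gamma$. This gives (P2). Choose the values of all the $F_i^\ell$ at coset representatives independently and uniformly.

Fix $\ell,\pi,w,w'$ and a match of $n=2^{-j}k$ non-diagonal pairs. Suppose first that $[w']_\ell-[w]_\ell\notin G_j^\ell$. Then the variables $F^\ell_{i'}([w']_\ell)$ are independent of each other and of all the $\Lambda_{j,i}w$. So the $n$ equations hold with probability at most $|E_j|^{-n}$.

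Otherwise $i\ne i'$ for every pair. Say $i<i'$ for at least half of them, the other case being symmetric. Revealing the variables in increasing order of their index bounds the probability by $|E_j|^{-n/2}$.

There are at most $\binom kn^2\le(2^je)^{2n}$ matches, and $|E_j|^{1/2}=2^{2j+4}$. Hence (P3) fails with probability at most $C2^{-n}$, where $C$ depends only on $j$.

For (P1), choose the coordinates $\ell=1,\dots,j$ in turn. For each coset, the earlier coordinates divide the indices $i$ into classes of equal size, and we need $F_i^\ell$ to be equidistributed on each class. The uniform frequency vector is the most likely of at most $(k+1)^{|E_j|}$ possibilities. So (P1) has probability at least $(k+1)^{-C'}$, with $C'$ depending only on $j$. For large $k$ this exceeds $C2^{-n}$.
\end{proof}

Fix the $k_j$. Given $L_j\to\infty$, put $H_0=1$ and $H_{j+1}=k_jL_jH_j$. Let $Y^\iota$ be the set of sequences $y=(w_j,p_j)_{j\ge0}$ with $w_j\in\W_j^\iota$ and $0\le p_j<H_j$ such that
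\[
p_j\equiv p_{j+1}\pmod{H_j},\qquad w_j=\Lambda_{j,i}w_{j+1}\quad\text{for } i=1+\lfloor p_{j+1}/(L_jH_j)\rfloor .
\]
By (P1), there is a measure on $Y^\iota$ for which each $(w_j,p_j)$ is uniformly distributed, and under it $w_j$ and $w_{j+1}$ are independent. The map $T^\iota$ adds $1$ to $p_j$ and keeps $w_j$, for all large $j$. The coordinates $(p_j)$ form the odometer.

An orbit is thus divided into \emph{$j$-blocks} of length $H_j$, each with a label $w_j$. A $(j+1)$-block labelled $w$ consists of $k_j$ \emph{runs}. The $i$-th run is made of $L_j$ consecutive $j$-blocks labelled $\Lambda_{j,i}w$. By (P1), $T^\iota$ is ergodic. Its entropy is zero because $H_j^{-1}\log|\W_j|\to0$.

\section{Proof of Theorem \ref{B}}

\subsection{Construction of the isomorphism}
Let $\gamma_\ell=\gamma_\nu$, where $\nu$ is the segment of length $\ell$ of an infinite branch. Then $[\gamma_{\ell+1}]_\ell=\gamma_\ell$, and $\gamma_\ell\in G_j^\ell$ for all large $j$. By (P2), for $j\ge \ell$ each $\Lambda_{j,i}$ induces a map $V_{j+1}^\ell\to V_j^\ell$. For large $j$ this map commutes with translation by $\gamma_\ell$.

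Given $y\in Y^0$, keep the $p_j$ and put $[w'_j]_\ell=[w_j]_\ell+\gamma_\ell$ for large $j$. Use the induced maps to define $[w_j']_\ell$ for the remaining $j\ge\ell$. These definitions are compatible as $\ell$ varies, and they determine a point $y'\in Y^1$. The map $y\mapsto y'$ preserves the measure and intertwines $T^0$ and $T^1$. The same formula gives its inverse. This proves (a).

\subsection{Proof of non-Kakutani equivalence}
Fix $\ell\ge1$. A pair of points $(y,y')$ is \emph{$j$-diagonal} if the indices of their runs form a diagonal pair for $w_{j+1}(y)$ and $w_{j+1}(y')$.

\begin{lem}\label{lem:count}
Let $j\ge\ell$ and $\pi:\W_j\to V_j^\ell$. Consider a match between the points of two orbit segments in $Y^0\cup Y^1$, each of length at most $n$. At most $2^{2-j}(n+2H_{j+1})$ matched pairs $(y,y')$ satisfy $\pi(w_j(y))=[w_j(y')]_\ell$ without being $j$-diagonal.
\end{lem}

\begin{proof}
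Fix a $(j+1)$-block in each segment. Among the pairs in question that join these blocks, take a maximal family in which no two use the same run. By (P3) it has fewer than $2^{-j}k_j$ members. By maximality, every pair in question between these blocks uses one of the at most $2^{1-j}k_j$ runs involved. So there are at most $2^{1-j}H_{j+1}$ of them. Since the match is monotone, it joins at most $2(n/H_{j+1}+2)$ pairs of blocks.
\end{proof}

Write $F=B\times T^0$, with measure $\mu$, and $F'=B\times T^1$, with measure $\mu'$. Let $(\omega_i)$ be the independent coordinates of $B$. Suppose $\Theta:A\to A'$ is an isomorphism between first return maps of $F$ and $F'$. Put $a=\mu(A)$ and $C=2/\mu'(A')$. Let $w'_j(x)=w_j(\Theta x^+)$, where $x^+$ is the first point of the forward orbit of $x$ that lies in $A$.

By the ergodic theorem, $n$ consecutive visits to $A'$ lie in a segment of length at most $Cn$, with probability tending to one. Since also $L_j\to\infty$,
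\begin{equation}\label{eq:slow}
\mu\{x: w_j\text{ and }w'_j\text{ are constant on }F^tx,\ 0\le t\le3H_j\}\longrightarrow1 .
\end{equation}
The next lemma removes the Bernoulli coordinates.

\begin{lem}\label{lem:noise}
There are maps $\pi_j:\W_j\to V_j^\ell$ with $\mu\{[w'_j]_\ell\ne\pi_j(w_j)\}\to0$.
\end{lem}

\begin{proof}
Choose $m\ge\ell$ with $(C+2)\sum_{i\ge m}2^{2-i}<a/4$. Let $\xi$ equal $[w'_m]_\ell$ on $A$, and a new symbol off $A$. Given $\varepsilon>0$, choose $m'$, $R$ and a function $\hat\xi$ of $(w_{m'},p_{m'},\omega_{[-R,R]})$ with $\mu\{\xi\ne\hat\xi\}<\varepsilon a/8$. For large $j$ put
\[
\mathcal D=(w_j,\ p_j,\ \omega_{[-R,H_j+R]}).
\]
Call $x$ \emph{good} if the segment $F^tx$, $0\le t<H_j$, has these properties:
\begin{itemize}
\item $w_j$ and $w_j'$ are constant on it;
\item $\xi=\hat\xi$ at all but $aH_j/8$ of its points;
\item at least $aH_j/2$ of its points lie in $A$, and their $\Theta$-images lie in an $F'$-segment of length at most $CH_j$.
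\end{itemize}
Good points have measure at least $1-\varepsilon-o(1)$.

Let $x_1,x_2$ be good points with the same $\mathcal D$. Then $\hat\xi$ agrees along their segments. So at $aH_j/4$ or more times both orbits are in $A$ and have the same $[w_m']_\ell$. These times define a match between two $F'$-segments.

Suppose that $[w_j'(x_1)]_\ell\ne[w_j'(x_2)]_\ell$. For each matched pair there is then an $i\in[m,j)$ such that the values of $[w'_i]_\ell$ agree and those of $[w'_{i+1}]_\ell$ do not. By (P2) the pair is not $i$-diagonal. Apply Lemma~\ref{lem:count} with $\pi=[\,\cdot\,]_\ell$. It bounds the number of matched pairs by $\sum_{i\ge m}2^{2-i}(C+2)H_j<aH_j/4$, a contradiction. Hence $[w_j']_\ell=\zeta(\mathcal D)$ on good points, for some function $\zeta$.

Now choose $t$ uniformly from the integers in $[2H_j,3H_j)$, independently of $x$. Let $\mathcal D^*$ be $\mathcal D(F^tx)$ with its first entry replaced by $w_j(x)$. Given $w_j(x)$, the variables $\mathcal D$ and $\mathcal D^*$ are independent and identically distributed. By \eqref{eq:slow}, $\zeta(\mathcal D)=\zeta(\mathcal D^*)$ with probability at least $1-2\varepsilon-o(1)$. Let $\pi_j(w)$ be the most likely value of $\zeta(\mathcal D)$ given $w_j=w$. Then $\mu\{[w_j']_\ell\neq\pi_j(w_j)\}\le3\varepsilon+o(1)$. As $\varepsilon$ is arbitrary, the lemma follows.
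\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(b)]
Apply Lemma~\ref{lem:count} with $\pi=\pi_j$ to the match that $\Theta$ defines along a long typical orbit. Together with Lemma~\ref{lem:noise}, this shows that the set of $x\in A$ for which $(x,\Theta x)$ is not $j$-diagonal has measure tending to zero.

Put $\Gamma_j=[w_j']_\ell-[w_j]_\ell$. At diagonal points, (P2) gives $\Gamma_j=\Gamma_{j+1}\in G_j^\ell$. The labels $w_j,w_{j+1}$ agree at $x$ and $x^+$ outside a set of measure $o(1)$. So this identity holds with $\mu$-probability tending to one.

By Lemma~\ref{lem:noise}, up to sets of measure $o(1)$, $\Gamma_j$ is a function of $w_j$ and $\Gamma_{j+1}$ is a function of $w_{j+1}$. These two labels are independent. Hence there are constants $\gamma_{\ell,j}\in G_j^\ell$ with $\mu\{\Gamma_j=\Gamma_{j+1}=\gamma_{\ell,j}\}\to1$. Comparing $j$ with $j+1$ shows that $\gamma_{\ell,j}$ is eventually equal to one element $\gamma_\ell$.

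By the definition of $\Gamma_j$, we have $[\gamma_{\ell+1}]_\ell=\gamma_\ell$, and the zeroth coordinate of $\gamma_\ell$ is $1$. Write $\gamma_\ell=\sum_{\nu\in S_\ell}\gamma_\nu$, where $S_\ell\subset\mathcal T$ is a finite set of sequences of length $\ell$. The last coordinate of $\gamma_\ell$ determines $S_\ell$. Then $|S_\ell|$ is odd, and every element of $S_\ell$ has an odd number of extensions in $S_{\ell+1}$. So $\mathcal T$ has an infinite branch.
\end{proof}

\section{A smooth realization result}\label{sec:real}

\subsection{The rotation and the roof function}
Let $\alpha$ have partial quotients $a_n=2^{n+4}$ and denominators $q_0=1,q_1=a_1,\dots$, and let $R$ be the rotation by $\alpha$. Let $\eta_n$ be $q_n\alpha$ minus the nearest integer, and put $\delta_n=|\eta_{n-1}|$. Let $I_n$ be the open interval between $0$ and $\eta_{n-1}$, and let $\Delta_n=I_n\cup\{0\}\cup I_{n+1}$. The following facts are standard.
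\begin{itemize}
\item The intervals $R^iI_n$ ($0\le i<q_n$) and $R^iI_{n+1}$ ($0\le i<q_{n-1}$) are disjoint. Their endpoints are the points $l\alpha$ with $0\le l<q_n+q_{n-1}$.
\item The first return map to $\Delta_n$ is $R^{q_n}$ on $I_n$ and $R^{q_{n-1}}$ on $I_{n+1}$.
\item Up to endpoints, $I_n$ is the union of $I_{n+2}$ and the \emph{cells} $I_{n,i}=R^{q_{n-1}+iq_n}I_{n+1}$, $0\le i<a_{n+1}$. The cells run in order from the far end of $I_n$ towards $0$.
\item We have $\|l\alpha\|\ge\delta_{n+1}$ for $0<l\le q_n$, and $q_n\delta_n\to1$.
\end{itemize}
Let $J_n$ and $K_n$ be the sets of points of $I_n$ at distance at least $2\delta_{n+1}$ and at least $4\delta_{n+1}$, respectively, from both ends. The $J_n$ are pairwise disjoint.

A sequence of smooth functions or vector fields is \emph{moderate} if, for each $k$, its $C^k$ norms are at most $C_k^n$ for some $C_k$. Objects defined over $I_n$ are measured in the variable $\vartheta=\theta/\delta_n$. The ratios $\delta_n/\delta_{n+k}$ are moderate for fixed $k$, whereas $\delta_n\le2^{-n^2/2}$. So $\delta_n$ times a moderate sequence is summable in every $C^k$ norm.

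Let $\psi_k$ be the convolution of $1_{\Delta_k}$ with a smooth probability density supported in $(-\delta_{k+2},\delta_{k+2})$, obtained by rescaling one fixed density. Put
\[
\tau=m_0+\sum_{k\ge1}m_k\psi_k,\qquad m_k=\lceil2^{-k}/\delta_k\rceil\quad(k\ge1),
\]
where $m_0$ is a large integer. We write $S_q$ for Birkhoff sums over $R$.

\begin{lem}\label{lem:roof}
Let $q=1$, or $q=q_n$, or $q=q_{n-2}+iq_{n-1}$ with $I_{n-1,i}\subset J_{n-1}$. Then each $S_q\psi_k$, and hence $S_q\tau$, is a constant integer on $J_n$.
\end{lem}

\begin{proof}
It suffices to show that $S_q1_{\Delta_k}$ is constant on the open $\delta_{k+2}$-neighbourhood $J'$ of $J_n$.

Let $k\ge n-1$. Then $J'$ lies in $I_n$, at distance more than $\delta_{n+1}$ from its ends. If $k\le n$, no interval $R^iI_n$ with $i<q_n$ contains an endpoint of $\Delta_k$. If $k>n$, the intervals $R^iJ'$ with $i<q_n$ miss $\Delta_k$. In both cases the sum is constant.

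Let $k\le n-2$. Then $J'\subset\Delta_k$, which settles $q=1$. For the other values of $q$, both $J'$ and $R^qJ'$ lie at distance less than $\delta_{k+1}$ from $0$. Up to sign and an additive constant, $1_{\Delta_k}(\theta)=\lfloor\theta-q_k\alpha\rfloor-\lfloor\theta-q_{k-1}\alpha\rfloor$. So the Birkhoff sum telescopes, and it can jump only where $\theta$ or $R^q\theta$ equals $l\alpha$ with $q_{k-1}<l\le q_k$. There is no such point in $J'$.
\end{proof}

\subsection{The diffeomorphism}
Let $\X=\R\times\T^2$, with coordinates $(s,u,\theta)$, and let $R$ act on $\theta$. Put $V_k=\{v:|v-\frac14|\le\frac1{16}(1+\frac1k)\}$ and $V=\bigcap_k V_k$.

A sequence $(\Pi_n)$ of diffeomorphisms of $\X$ is \emph{admissible} if $\Pi_n$ is obtained by solving
\[
\frac{d(u,\theta)}{dv}=X_n(v,u,\theta),\qquad \frac{ds}{dv}=-c_n(v,u,\theta)
\]
from $v=0$ to $v=1$. Here $X_n$ and $c_n$ are moderate and supported in $V\times\T\times J_n$, and $X_n(v,\cdot)$ is divergence free. Termwise compositions of finitely many admissible sequences are admissible.

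\begin{prop}\label{prop:real}
Let $(\Pi_n)$ be admissible, and put $\Pi=\prod_n\Pi_n$. Let $G$ be the time-one map of an isotopy of $\X$ that preserves $\theta$ and is Hamiltonian in $(s,u)$, with a smooth Hamiltonian of period $1$ in $s$. If $m_0$ is large and
\[
D=R\,G\,\sigma^{-\tau}\,\Pi,
\]
then $\sigma_D$ is isomorphic to some $f\in\Diff(\T^3,\lambda)$.

Suppose also that $G$ is fixed, that each $(X_n,c_n)$ depends on only finitely many nodes of a tree, and that the bounds are uniform. Then one $m_0$ works for all trees, and $f$ depends continuously on the tree.
\end{prop}

\begin{proof}
\emph{Coordinates.} Choose $\beta_k\ge0$ supported in $V_k$, with integral $1$, equal on $V_{k+1}$ to a constant at least $1$, and with $\|\beta_k\|_{C^i}=O(k^{2i})$. Put
\[
\rho(v,\theta)=m_0+\sum_k m_k\beta_k(v)\psi_k(\theta),\qquad
\bar\rho(v)=\int_\T\rho\,d\theta,\qquad
y=\frac1{\bar\rho(v)}\int_0^\theta\rho(v,\theta')\,d\theta'.
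\]
Then $\int_0^1\rho\,dv=\tau$. Since $m_k\int\psi_k=O(2^{-k})$, the function $\bar\rho$ is smooth and the pure $v$-derivatives of $y$ are bounded. The map $(v,\theta)\mapsto(v,y)$ is a homeomorphism, and a diffeomorphism off $\Sigma=V\times\{0\}$. It is the identity for $v\notin V_1$.

We claim that $\theta$ is a smooth function of $(v,y)$. Let $O_n=V_n\times[-2\delta_n,2\delta_n]$ with $n\ge3$. On $O_n\setminus O_{n+1}$ the terms of $\rho$ with $k>n$ vanish, while $\psi_{n-2}=1$ and $\beta_{n-2}\ge1$. So on this set $\delta_n\rho$ is moderate, and it is at least $2^{-n}\delta_n/\delta_{n-2}$. Thus $y$ is a moderate function of $(v,\vartheta)$, and $1/\partial_\vartheta y$ is at most exponentially large in $n$. By the formulas for the derivatives of an inverse, $\vartheta$ is a moderate function of $(v,y)$. Hence $\theta=\delta_n\vartheta$ and all its derivatives tend to zero at $\Sigma$. This proves the claim.

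\emph{The flow.} Let $M$ be $[0,1]\times\T^2$, with smooth coordinates $(v,u,y)$ and with $(1,u,y)$ glued to $(0,u,y+\alpha)$. It is diffeomorphic to $\T^3$. Put $X=\sum X_n$ and $c=\sum c_n$. Since $\rho\ge m_0+m_n$ on $V\times J_n$, we have $|c|\le\rho/2$ for large $m_0$. In the coordinates $(v,u,\theta)$ define
\[
Z=\frac{\partial_v+X}{\rho+c},\qquad \Omega=(\rho+c)\,dv\wedge du\wedge d\theta .
\]
Then
\[
\Omega=\bar\rho\,(1+c/\rho)\,dv\wedge du\wedge dy,\qquad
\iota_Z\Omega=du\wedge d\theta+\iota_X(dv\wedge du\wedge d\theta).
\]
By Lemma~\ref{lem:roof}, $\rho$ is a constant on $V\times J_n$, and this constant is at least $2^{-n}/\delta_n$. So $\vartheta$ is there an affine function of $y$ with slope $O(2^n)$. Consequently $c_n/\rho$ and $\iota_{X_n}(dv\wedge du\wedge d\theta)$ are $\delta_n$ times moderate sequences in the coordinates $(v,u,y)$. Therefore $\Omega$ is a smooth volume form on $M$, and $\iota_Z\Omega$ is a smooth closed form. So $Z$ extends to a smooth vector field that preserves $\Omega$.

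The orbit of $(0,u,\theta)$ with $\theta\ne0$ reaches $v=1$ after time $\tau(\theta)+\int c\,dv$. Here we use that $\rho$ does not depend on $\theta\in J_n$. Hence the time-one map $Z^1$ is isomorphic to $\sigma_{D'}$ for $D'=R\sigma^{-\tau}\Pi$.

\emph{Inserting $G$.} The region $v\ge1/2$ is a flow box with time coordinate $s=m_0(v-1)$. In it $Z^1=\sigma$. Multiply the Hamiltonian of $G$ by a smooth function of $s$ that is $0$ for $s\le0$ and $1$ for $s\ge1$, and let $K$ be the new time-one map. Then $K=\Id$ for $s\le0$, and $K=G$ for large $s$. So $K\sigma K^{-1}$ equals $\sigma$ outside a bounded range of $s$.

For large $m_0$ we can shift this range by an integer into the flow box, and replace $Z^1$ there by the shifted copy of $K\sigma K^{-1}$. An orbit that enters along the points $\sigma^ix$ now leaves along the points $\sigma^iGx$. So the new diffeomorphism is isomorphic to $\sigma_D$.

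Finally, integrating the normalized density of $\Omega$ in one coordinate after another gives a diffeomorphism from $M$ to $\T^3$ that carries it to $\lambda$. This diffeomorphism depends continuously on $\Omega$. The series for $\Omega$ and $\iota_Z\Omega$ converge in $C^\infty$, uniformly in the tree. This gives the last assertion.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{sec:C}

We take $d=3$ until Section~\ref{sub:high}. Fix $\mathcal T$ and $\iota$. Put $D_0=R\sigma^{-\tau}$ and $\X_I=\R\times\T\times I$. Maps of $\T^2$ act on $\X$ by fixing $s$.

\subsection{Columns and active cells}
Let $\kappa_j=1-2^{-j-1}$. Choose disjoint closed intervals $U_w\subset(0,1)$, $w\in\W_j^\iota$, of equal length and of total length $\kappa_j$. We call them the \emph{$j$-columns}. We let $g$ act on each $\R\times U_w$ through the increasing affine identification of $U_w$ with $[0,1]$, and as the identity off the columns. This is smooth by Lemma~\ref{lem:g}(a).

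We shall choose integers $2\le n_0<n_1<\cdots$, and we put $n_{-1}=0$. \emph{Level} $n$ uses the $j$-columns when $n_{j-1}<n\le n_j$. \emph{Step} $n$ leads from level $n$ to level $n+1$. Its data are:
\begin{itemize}
\item an even number $b_n$ of \emph{active} cells $I_{n,i}\subset K_n$;
\item an area-preserving diffeomorphism $h_n$ supported in $\T\times K_n$;
\item a smooth function $\chi_n:\T\to[0,1]$ equal to $1$ on the columns of level $n+1$.
\end{itemize}
They will satisfy the following for every active cell $I$.
\begin{enumerate}[label=(S\arabic*)]
\item For each column $U'$ of level $n+1$, the map $h_n$ sends $U'\times I$ onto a rectangle $U\times I^*$, where $U$ is a column of level $n$ and $I^*\subset K_n$. On $U'\times I$ it is affine, with positive diagonal linear part.
\item If $\chi_n(u)\ne0$ and $u$ lies in no column of level $n+1$, then $h_n(\{u\}\times I)$ misses the columns of level $n$.
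\end{enumerate}
The first $b_n/2$ active cells are called \emph{positive}, and the others \emph{negative}.

At an \emph{ordinary} step, $n\notin\{n_j\}$, we take $h_n=\Id$ and $\chi_n=1$. The active cells are those with $4\le i<a_{n+1}-4$.

For the \emph{special} step $n_j$, choose disjoint closed intervals $Q_1<\dots<Q_{k_j}$ in $(0,1)$, each of length $\kappa_j/k_j$. By (P1), for each $w\in\W_j^\iota$ the rectangles $U_{w'}\times Q_i$ with $\Lambda_{j,i}w'=w$ have total area $\kappa_{j+1}|U_w|<|U_w|$. So area-preserving affine maps with positive diagonal linear part carry them to disjoint rectangles of the form $U_w\times Q^*$, with $Q^*\subset(0,1)$.

By isotopy extension and Moser's theorem, there is a compactly supported area-preserving isotopy of $(0,1)^2$ whose time-one map $h$ agrees with these affine maps near the rectangles. Choose $\chi$ equal to $1$ on the $(j+1)$-columns and supported so close to them that (S2) holds over the $Q_i$.

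Identify $(0,1)$ affinely with $I_{n_j}$ so that the cells run from left to right, and let $h_{n_j}=h$ and $\chi_{n_j}=\chi$. Only finitely many $h$ occur as $\mathcal T$ and $\iota$ vary. So we can take $n_j$, independently of both, so large that:
\begin{itemize}
\item the isotopy is supported over $K_{n_j}$, and the $Q_i$ lie in $K_{n_j}$;
\item the $C^j$ norms of $\chi$, of $h^{\pm1}$, and of the generating vector field are at most $n_j$;
\item each $Q_i$ contains $b$ cells that cover a proportion at least $\kappa_j$ of it, where $b>j$ is even and independent of $i$.
\end{itemize}
These cells are the active ones. The sequences $h_n^{\pm1}$ and $\chi_n$ are then moderate. Put
\[
N_n=b_1\cdots b_{n-1},\qquad L_j=\frac1{k_j}\prod_{n_{j-1}<n\le n_j}b_n ,
\]
with $N_1=1$. Then $L_j\to\infty$, and $N_n=H_j$ for $n=n_{j-1}+1$. None of these numbers depends on $\mathcal T$ or $\iota$.

\subsection{The cancellation scheme}
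Write $[A,t]=\sigma^{-t}A^{-1}\sigma^tA$. By Lemma~\ref{lem:g}(a),
\begin{equation}\label{eq:switch}
[g^N,0]=\Id,\qquad [g^N,\tfrac12]=g^{2N}.
\end{equation}
Choose a moderate sequence of functions $t_n:I_n\to[0,\frac12]$, supported in $J_n$ and equal to $\frac12$ on $K_n$. On $\X_{I_{n+1}}$ put
\[
\Xi_n=[g^{N_n},t_{n+1}],
\]
where $g$ acts on the columns of level $n+1$. Let $\Psi_n$ be the translate of $\Xi_n$ over each positive cell of $I_n$, the translate of $\Xi_n^{-1}$ over each negative cell, and the identity elsewhere.

We define maps $D_n$, $n\ge2$, starting from $D_2=D_0\Psi_1$. For $n\ge2$, let $M_n$ be the first negative cell of $I_{n-1}$, and write $M_n=R^{\mu_n}I_n$ with $0<\mu_n<q_n$. Let $t^+$ be $\chi_n(u)$ times the translate of $t_{n+1}$ over each positive cell of $I_n$, and zero elsewhere. Define $t^-$ in the same way with the negative cells. Put
\begin{gather*}
\In_n=h_n\sigma^{t^-},\qquad
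\Mid_n=R^{\mu_n}\,h_n\sigma^{t^+-t^-}h_n^{-1}\,R^{-\mu_n},\qquad
\Out_n=R^{q_n}\,\sigma^{-t^+}h_n^{-1}\,R^{-q_n},\\
D_{n+1}=\Out_n\,D_n\,\In_n\,\Mid_n .
\end{gather*}
The maps $\In_n$ and $\Out_n$ are supported over $J_n$. The map $\Mid_n$ is a twist supported over $M_n\subset J_{n-1}$.

\begin{lem}\label{lem:cancel}
For $n\ge1$, the first return map of $D_{n+1}$ to $\X_{\Delta_n}$ is $D_0^{q_n}\Psi_n$ over $I_n$ and $D_0^{q_{n-1}}$ over $I_{n+1}$. The return times are $q_n$ and $q_{n-1}$.
\end{lem}

\begin{proof}
For $n=1$ this is the definition. Assume it for $n-1$. Since $\Psi_{n-1}$ preserves $\theta$, a $D_n$-orbit that starts over $I_n$ visits the cells of $I_{n-1}$ in order and then returns to $\X_{\Delta_n}$. By Lemma~\ref{lem:roof}, the power of $D_0$ that leads from $J_n$ to an active cell shifts $s$ by an integer. The map $\Xi_{n-1}$ is supported over $J_n$ and commutes with $\sigma$. So each active cell contributes the same map $\Xi_{n-1}^{\pm1}$, and over $I_n$ we get
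\[
D_n^{\mu_n}=D_0^{\mu_n}W_n\quad\text{with}\quad W_n=\Xi_{n-1}^{\,b_{n-1}/2},
\qquad\qquad D_n^{q_n}=D_0^{q_n}W_n^{-1}W_n=D_0^{q_n}.
\]
The map $W_n$ is the identity off the columns of level $n$. Over $K_n$ it equals $g^{N_n}$, by \eqref{eq:switch}.

An orbit that starts over $I_{n+1}$ meets no cell of $I_{n-1}$. It returns by $D_0^{q_{n-1}}$ to the cell $I_{n,0}$, which is disjoint from $J_n$. So the three new maps do not affect it.

An orbit that starts over $I_n$ meets each new map once: $\In_n$ at time $0$, $\Mid_n$ at time $\mu_n$, and $\Out_n$ on its return. Twists commute with each other, and $S_{q_n}\tau$ is constant on $J_n$. So the return map of $D_{n+1}$ over $I_n$ is
\begin{equation}\label{eq:word}
D_0^{q_n}\ \sigma^{-t^+}\,\hat W^{-1}\,\sigma^{t^+-t^-}\,\hat W\,\sigma^{t^-},\qquad \hat W=h_n^{-1}W_nh_n .
\end{equation}

Let $I$ be an active cell and $U'$ a column of level $n+1$. On $\R\times U'\times I$ we have $\hat W=g^{N_n}$ by (S1). The product of the last five factors in \eqref{eq:word} is then $[\hat W,t^+]$ if $I$ is positive, and $[\hat W,t^-]^{-1}$ if $I$ is negative.

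At any other point where $t^+$ or $t^-$ is non-zero, $\hat W$ is the identity by (S2), and the twists cancel. The remaining set is invariant under $\hat W$. On it the twists are trivial, and the product is $\hat W^{-1}\hat W=\Id$. Thus \eqref{eq:word} equals $D_0^{q_n}\Psi_n$.
\end{proof}

Off a null set the maps $D_n$ are eventually constant. Let $D$ be their limit. Conjugating $D$ by $\prod_n\Out_n$ gives
\[
R\,\Psi_1\,\sigma^{-\tau}\prod_{n\ge1}\Pi_n,\qquad \Pi_1=\Mid_2,\qquad \Pi_n=\In_n\,\Mid_{n+1}\,\Out_n\quad(n\ge2).
\]
Here we used that $\tau$ is an integer on the support of $\Psi_1$.

The sequence $(\Pi_n)$ is admissible, because each term is a product of at most five moderate twists and translates of $h_n^{\pm1}$. The bounds are uniform, and each term depends on finitely many nodes of $\mathcal T$.

The family $t\mapsto[g,t]$ is generated, up to sign, by the Hamiltonian $(u\circ g-u)\circ\sigma^t$, which is periodic in $s$. So $G=\Psi_1$ satisfies the hypothesis of Proposition~\ref{prop:real}, and it does not depend on $\mathcal T$. We obtain a diffeomorphism $\Phi_\iota(\mathcal T)\in\Diff(\T^3,\lambda)$ that is isomorphic to $\sigma_D$ and depends continuously on $\mathcal T$. It remains to identify $\sigma_D$.

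\subsection{The first return map}
For $n\ge2$, an \emph{$n$-box} is a set $\R\times U_w\times K_n$, where $U_w$ is a column of level $n$. Follow it under $D_n$ until it returns to $\X_{\Delta_n}$. It arrives at each of the $b_{n-1}$ active cells of $I_{n-1}$. If $n\ge3$, then at each of them $\In_{n-1}$ carries it into an $(n-1)$-box. The label of that box is $w$ at an ordinary step, and $\Lambda_{j,i}w$ for a cell in $Q_i$ at a special step.

Repeating this down to level $1$ gives $N_n$ arrivals at active cells of $I_1$. We call these arrivals \emph{marked}, and we record each of them just before $\Psi_1$ acts. At the $p$-th marked arrival, $0\le p<N_n$, the box has the form $\R\times U\times C_n(w,p)$. Here $U$ is the single $0$-column, and $C_n(w,p)$ is an interval of length $|K_n||U_w|/|U|$. These intervals are disjoint. They stay the same if we follow the box under $D$, since the additional twist $\Mid_n$ preserves boxes.

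\emph{The base.} Let $C_n=\bigcup_{w,p}C_n(w,p)$ and $C=\bigcap_n C_n$. At the levels $n=n_{j-1}+1$, the inclusions between the intervals are exactly the relations that define $Y^\iota$. The ratio $|C_{n+1}|/|C_n|$ is positive. It equals $1-O(2^{-n})$ at an ordinary step and $1-O(2^{-j})$ at step $n_j$. So $|C|>0$, and $C$ with normalized Lebesgue measure is identified with $Y^\iota$.

Put $E=\R\times U\times C$. The first return map of $D$ to $E$ leads from one marked arrival to the next, so it acts on $C$ as $T^\iota$.

The points of the $n$-boxes whose marked arrivals lie in $E$ form a proportion $|C|/|C_n|$ of these boxes. Their orbits take $q_n$ steps to return to $\X_{\Delta_n}$. So the $D$-saturation of $E$ has measure at least $q_n|K_n|\kappa_j|C|/|C_n|$ in $\X/\sigma$, where $j$ is the index of the columns of level $n$. This quantity tends to $1$. Hence almost every orbit meets $E$.

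\emph{The fibre.} Identify each $\R\times U_w$ with $\mathbb S$. At a marked arrival, the coordinate $z\in\mathbb S$ undergoes $g^{2\epsilon}$, where $\epsilon=\pm1$ is the sign of the cell of $I_1$. Until the next marked arrival only three things happen to the box:
\begin{itemize}
\item affine maps $h_n^{\pm1}$, which do not change $z$;
\item twists by $\pm\frac12$;
\item stretches that contain no active cell at some level, and so act as powers of $D_0$ by Lemma~\ref{lem:cancel}.
\end{itemize}
The stretches shift $s$ by integers. Indeed, by Lemma~\ref{lem:roof} these shifts are differences of integer Birkhoff sums. So the return map is $z\mapsto\sigma^{-r_0}g^{2\epsilon}z$, with $r_0\in\frac12\Z$. Both $\epsilon$ and $r_0$ depend only on the odometer coordinates, and not on $\mathcal T$ or $\iota$.

Let $c\in\frac12\Z$ be the total shift accumulated between the start of an $n$-box and one of its marked arrivals. Call $(-1)^{2c}\epsilon$ the \emph{effective sign} of that arrival. We claim that under $D_n$ the effective sign is $+$ for the first $N_n/2$ marked arrivals and $-$ for the others. For $n=2$ this holds by the definition of the positive and negative cells.

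Assume the claim for $n$, and follow an $(n+1)$-box through an active cell of $I_n$. If the cell is positive, the new twists add $\frac12$ to $c$ at $M_n$ and remove it at the end of the passage. If it is negative, they add $\frac12$ at the start and remove it at $M_n$. The visit to $M_n$ lies between the first $N_n/2$ marked arrivals and the others. So all $N_n$ marked arrivals of this passage have the sign of the cell as their effective sign. This proves the claim for $n+1$.

Almost every two consecutive visits to $E$ belong to one such passage, and so have the same effective sign. Therefore $r_0$ is an integer exactly when $\epsilon$ is the same at both visits. Now conjugate the return map by $\sigma^{1/2}$ on the set $\{\epsilon=-1\}$. By Lemma~\ref{lem:g}(a) it becomes
\[
(z,y)\longmapsto(\sigma^{-r(y)}g^2z,\ T^\iota y),
\]
where $r$ is an integer-valued function on the odometer that does not depend on $\mathcal T$ or $\iota$. This is \eqref{eq:model}.

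Each step of $D$ lowers $s$ by at least $m_0/2$ minus a constant. So $r>\max\varphi$ for large $m_0$. The function $r$ is integrable because the total volume is finite. This proves Theorem~\ref{C} for $d=3$.

\subsection{Higher dimensions}\label{sub:high}
For $d\ge4$, add a coordinate $\zeta\in\T^{d-3}$ to the section. Proposition~\ref{prop:real} holds with the same proof, with $X_n$ divergence free in $(u,\zeta,\theta)$. Take $k_j$ divisible by $2^{d-3}|\W_j|$. Choose closed cubes $P_j\subset(0,1)^{d-3}$ of volume $\kappa_j$, and give the boxes the extra factor $P_j$. Ordinary steps are unchanged.

At the special step $n_j$, take $|Q_i|=\kappa_j^2/k_j$. Choose $2^{d-3}$ disjoint congruent cubes in the interior of $P_j$, of almost half its side length. Map the sets $U_{w'}\times P_{j+1}\times Q_i$ with $\Lambda_{j,i}w'=w$, by volume-preserving diagonal affine maps, onto disjoint congruent sets $U_w\times P^*\times Q^*$, where $P^*$ is one of these cubes. There is room, because their total volume is $\kappa_{j+1}^2|U_w||P_j|$. Multiply $\chi$ by a function $\chi'(\zeta)$ that equals $1$ on $P_{j+1}$ and is supported close to it.

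In Lemma~\ref{lem:cancel}, the only change is that $\Xi_n$ depends on $\zeta$. At a special step it is $[g^{N_n},\chi't_{n+1}]$. At an ordinary step $n\ge2$ it is $[W_n,t_{n+1}]$, with $W_n$ taken over $K_n$, where it does not depend on $\theta$. In both cases $\Xi_n$ is the same for all active cells, so the cancellation is still exact. It also still equals $[g^{N_n},t_{n+1}]$ when $\zeta$ lies in the cube of level $n+1$.

The sets $C_n(w,p)$ are now rectangular boxes in $(\zeta,\theta)$ whose diameters tend to zero. The rest of the argument is unchanged. This completes the proof of Theorem~\ref{C}. \qed

\end{document}
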